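\documentclass[leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\renewcommand{\S}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ot}{\otimes}
\newcommand{\ovl}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{\bfseries A Jordan theorem for unitary braided categories and the range of the statistical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

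\begin{abstract}
We prove an analogue of Jordan's theorem on finite linear groups for unitary braided fusion categories. If such a category has M\"uger center $\mathrm{Vec}$ or $\mathrm{sVec}$ and is generated by an object of dimension at most $D$, then its invertible objects and some quantum group categories at roots of unity generate a subcategory of index at most $J(D)$. In particular, with finitely many exceptions for each $D$, a simple unitary modular category with a nontrivial simple object of dimension at most $D$ is a Chern--Simons category. In this sense, exotic theories such as the Haagerup double are sporadic. We also prove that every finitely generated unitary braided category, finite or not, has a unitary tensor functor to a fusion category. It follows that the finite statistical dimensions of the sectors of all conformal nets, rational or not, lie in a closed well-ordered set of cyclotomic integers.
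\end{abstract}

\tableofcontents

\section{Introduction}

The sectors of finite index of a conformal net form a rigid $C^*$-tensor category with a unitary braiding, and the Jones index of a sector is the square of its dimension \cite{FRS89,LR97}. The classical examples come from compact groups, lattices and loop groups, and Moore and Seiberg conjectured that Chern--Simons theory accounts for all rational theories \cite{MS89}. The double of the Haagerup subfactor has long been the main candidate for a counterexample \cite{HRW08,EvG11}. It is now known to occur in conformal field theory: Arhancet obtains it as the representation category of a completely rational net of central charge eight \cite{Arh26}, see also \cite{Hua26,DJX26}. This leaves the question of how much room there is for such theories. We show that there is only a finite amount of it, once the dimension of a generating object is bounded.

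We call a unitary braided category \emph{reduced} if its M\"uger center is $\mathrm{Vec}$ or $\mathrm{sVec}$. Every unitary braided category is the equivariantization of a reduced one by a compact group (Proposition \ref{prop:facts}). We denote by $\Q(\g,\ell)$ the unitary modular category of the quantum group of a simple Lie algebra $\g$ at $q=e^{i\pi/\ell}$, and by $\Q_0(\g,\ell)$ its subcategory with highest weights in the root lattice. An exponent $\pm$ indicates the braiding or its reverse, and $\C_{\mathrm{pt}}$ is the subcategory generated by the invertible objects.

\begin{thm}\label{thm:A}
For every $D\geq1$ there is a constant $J$ with the following property. Let $\C$ be a reduced unitary braided fusion category generated by an object of dimension at most $D$.
\begin{enumerate}
\item There are simple Lie algebras $\g_1,\dots,\g_r$, with $r\geq0$ and $\sum\dim\g_i\leq J$, and a braided functor
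\[
\Q_0(\g_1,\ell_1)^\pm\boxtimes\dots\boxtimes\Q_0(\g_r,\ell_r)^\pm\boxtimes\C_{\mathrm{pt}}\longrightarrow\C
\]
whose image $\S$ satisfies $\dim\C\leq J\dim\S$.
\item The centralizer $\S'$ has dimension at most $2J$, hence belongs to a finite list which depends only on $D$. The subcategory $\S\vee\S'$ contains $Y\ot\ovl Y$ for every simple object $Y$.
\end{enumerate}
\end{thm}

There is no hypothesis on the rank or on the fusion rules. We call a fusion category \emph{simple} if it has no fusion subcategory other than $\mathrm{Vec}$ and itself.

\begin{cor}\label{cor:simple}
For every $D$, all but finitely many of the simple unitary modular categories with a nontrivial simple object of dimension at most $D$ are pointed or are the modularization of some $\Q_0(\g,\ell)^\pm$.
\end{cor}

These statements are proved in Section \ref{sec:final}. A sequence of fusion categories of growing rank has an infinite category as its limit, so the proof needs a description of the infinite ones. This description also applies to conformal nets which are not rational.

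\begin{thm}\label{thm:B}
Let $\C$ be a unitary braided category generated by one object, possibly with infinitely many simple objects.
\begin{enumerate}
\item If $\C$ is reduced, then it has finitely many simple objects up to tensoring with invertible objects.
\item There is a unitary tensor functor from $\C$ to a unitary braided fusion category.
\end{enumerate}
\end{thm}

This is proved in Section \ref{sec:infinite}. It is a braided counterpart of the theorem of Doplicher and Roberts \cite{DR89}: infinite families of sectors come only from compact gauge groups and from abelian charges. The functor in part 2 need not be braided.

\begin{thm}\label{thm:C}
The set $\Delta$ of the dimensions of all nonzero objects of all unitary braided categories is a closed well-ordered subset of $[1,\infty)$, and its elements are cyclotomic integers. In particular, for every $t\geq1$ there is $\varepsilon>0$ such that no sector of any conformal net has statistical dimension in $(t,t+\varepsilon)$.
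\end{thm}

Jones showed that the indices below $4$ form a sequence increasing to $4$, and that all larger values occur for subfactors \cite{Jon83}. By Theorem \ref{thm:C}, for superselection sectors the quantization of the index continues along the whole real line. Corollary \ref{cor:nets} extends the cyclotomicity to the subfactors which arise from a net in the sense of Bischoff \cite{Bis17}, with no rationality assumption.

\paragraph{Earlier work.} Braided categories generated by an object of dimension less than two were classified by Fr\"ohlich and Kerler \cite{FK93}. Longo and Rehren found gaps in the range of the index of a braided endomorphism just above $4$ \cite{Lon92,Reh95}, and Calegari, Morrison and Snyder found gaps for the dimensions of fusion categories just above $2$ \cite{CMS11}. Cyclotomicity was known for fusion categories \cite{ENO05}. Quantum group categories of classical type have been recognized from their full fusion rules in \cite{KW93,TW05}, and in \cite{CGY26} for $\mathfrak{sl}_N$. The finiteness theorem of \cite{BNRW16} bounds the rank and not the dimension of a generator. We are not aware of earlier versions of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} in arbitrary dimension.

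Passing to a limit in order to prove a Jordan theorem is the strategy of \cite{LP11,BGT12}. Our main external inputs are the amenability theorem of Longo and Roberts \cite{LR97}, the associator of Drinfeld \cite{Dri90} and Tannakian duality. The positivity argument which quantizes the level in Lemma \ref{lem:level} follows the idea of \cite{Jon83}. The constant $J$ is not effective, and we do not decide whether the finitely many exceptional categories are realized by conformal nets.

\paragraph{Structure of the paper.} Section \ref{sec:prelim} fixes the notation. Section \ref{sec:infinite} proves Theorem \ref{thm:B}. Section \ref{sec:limits} finds a compact Lie group in a limit of fusion categories and identifies the nearby objects with modules of its quantum group. Section \ref{sec:presentation} shows that this local identification extends to the whole quantum group category. Section \ref{sec:final} proves the remaining statements.

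\section{Preliminaries}\label{sec:prelim}

\subsection{Unitary braided categories}

A \emph{unitary braided category} is a rigid $C^*$-tensor category with simple unit, direct sums, subobjects and a unitary braiding $c$. Subcategories are full and closed under sums, subobjects, tensor products and conjugates. We write $d$ for the dimension, $\tr$ for the normalized trace, and
\[
M_{Y,Z}=c_{Z,Y}c_{Y,Z},\qquad s(Y,Z)=\tr(M_{Y,Z}).
\]
Then $s(Y,Z)=1$ if and only if $M_{Y,Z}=1$. For simple $Z$, the map $Y\mapsto d(Y)s(Y,Z)$ is a character of the fusion ring. An object $Y$ is \emph{transparent} if $M_{Y,Z}=1$ for all $Z$, and these objects form the M\"uger center. A transparent fermion $\psi$ has twist $-1$, so that $\psi\ot Y\not\cong Y$ for simple $Y$.

\begin{prop}\label{prop:facts}
Let $\C$ be a unitary braided category.
\begin{enumerate}
\item If $X\cong\ovl X$, then $(\dim\Hom(1,X^{\ot2m}))^{1/2m}\to d(X)$ \cite[Theorem 5.31]{LR97}.
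\item The transparent objects with trivial twist form a category $\Rep(G)$ with $G$ compact \cite{DR89}. There are a reduced unitary braided category $\widehat\C$ and a dominant unitary braided functor $F\colon\C\to\widehat\C$. The group $G$ acts continuously on the spaces $\Hom(FY,FY')$, compatibly with compositions, adjoints and tensor products, and the invariants are $\Hom(Y,Y')$. The $G$-module $\Hom(FY,FY')$ is, up to duality, the largest subobject of $Y'\ot\ovl Y$ in $\Rep(G)$. The same de-equivariantization can be performed for any subcategory of $\Rep(G)$ \cite{Mug00}.
\item Dimensions in a unitary fusion category are cyclotomic integers, and there are finitely many unitary braided fusion categories of bounded dimension \cite{ENO05}.
\item If $\C$ is a fusion category and $\S$ contains its M\"uger center $\C'$, then $\S''=\S$ and $\dim\S\dim\S'=\dim\C\dim\C'$. If $\C'$ is pointed, a dominant braided functor $\C\to\D$ is the de-equivariantization by a group of transparent invertible objects, and $\D'$ is the image of $\C'$ \cite{DGNO10,DMNO13}.
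\end{enumerate}
\end{prop}

We say that a subcategory $\S$ has \emph{finite index} in $\C$ if there is an object $Z$ such that each simple object of $\C$ is contained in $Z\ot Y$ for some $Y\in\S$. This relation is transitive.

\begin{lemma}\label{lem:schreier}
If $\C$ is generated by one object and $\S$ has finite index, then $\S$ is generated by one object.
\end{lemma}

\begin{proof}
Take a self-conjugate generator $X$, and $Z\supset1$ as above. Choose $Y_1\in\S$ with $X\ot Z\subset Z\ot Y_1$, so that $X^{\ot n}\subset Z\ot Y_1^{\ot n}$. A simple object $U$ of $\S$ is then contained in some $Z_1\ot Y_1^{\ot n}$ with $Z_1\subset Z$ simple, and $Z_1\in\S$ by Frobenius reciprocity. Hence $Y_1$ and the summands of $Z$ lying in $\S$ generate $\S$.
\end{proof}

\subsection{Quantum groups}\label{sec:qg}

Let $\g$ be simple, with weight lattice $P$, root lattice $Q$, coroot lattice $Q^\vee$, fundamental weights $\omega_i$, highest root $\theta$ and Weyl vector $\rho$. Short roots have squared length $2$, and $(\theta,\theta)=2m$. The simple module of highest weight $\lambda$ is denoted by $V_\lambda$ or by $\lambda$, and $m_V(\nu)$ is the multiplicity of the weight $\nu$ in $V$. For a small real number $\hbar\neq0$, put $q=e^{i\pi\hbar}$ and
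\[
\chi_x(V)=\sum_\nu m_V(\nu)q^{2(x,\nu)},\qquad \delta(x)=\prod_{\alpha>0}\sin\big(\pi\hbar(x,\alpha)\big).
\]
We have $\chi_x=\chi_y$ if and only if $x\in Wy+\hbar^{-1}Q^\vee$, where $W$ is the Weyl group.

Let $\Q_\hbar$ be the ribbon category of tilting modules of $U_q(\g)$. Any fixed finite collection of tensor products of modules $V_\lambda$ has the classical decomposition when $\hbar$ is small. On such a collection the structure depends continuously on $\hbar$, the involution of \cite{Kir96,Wen98} is positive, and the braiding is unitary. If $\hbar=1/\ell$ with $\ell\in m\Z$, the quotient of $\Q_\hbar$ by negligible morphisms is the unitary modular category $\Q(\g,\ell)$ \cite{BK01,Wen98}. Its simple objects are indexed by
\[
\Lambda=\{\lambda\text{ dominant}:(\lambda+\rho,\theta)<\ell\}.
\]
We have $d(\lambda)=\delta(\lambda+\rho)/\delta(\rho)$, and a loop colored by $V$ around $\lambda$ acts by $\chi_{\lambda+\rho}(V)$. The M\"uger center of $\Q_0(\g,\ell)$ is pointed, of dimension at most $|P/Q|$.

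\subsection{Ultraproducts}\label{sec:ultra}

Fix a free ultrafilter on $\mathbb N$. We say that a property holds \emph{for most $k$} if it holds on a set of the ultrafilter. Let $K$ be the ultrapower of $\mathbb C$, an algebraically closed field.

Let $\C_k$ be a unitary braided category generated by an object $X_k$, with $\sup_kd(X_k)<\infty$. Replacing $X_k$ by $1\oplus X_k\oplus\ovl X_k$, we assume that it is self-conjugate and contains $1$. Consider the sequences $Y=(Y_k)$ such that $Y_k$ is contained in $n$ copies of $X_k^{\ot n}$ for some fixed $n$. They are the objects of two categories.
\begin{itemize}
\item In $\C^*$, the morphism spaces are the ultraproducts of the spaces $\Hom(Y_k,Y'_k)$.
\item In $\C^\infty$, they are the bounded sequences modulo those tending to zero.
\end{itemize}
Since $\dim\Hom(Y_k,Y'_k)\leq d(Y_k)d(Y'_k)$, both categories are semisimple. They have the same simple objects and the same fusion rules, and any given fusion rule holds in $\C_k$ for most $k$. The category $\C^*$ is $K$-linear and braided. The category $\C^\infty$ is a unitary braided category generated by $X=(X_k)$, with $d(Y)=\lim d(Y_k)$.

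\section{Finitely generated unitary braided categories}\label{sec:infinite}

\begin{lemma}\label{lem:near}
Let $\C$ be reduced and generated by $X$. There is $\varepsilon>0$ such that every simple object $Y$ with $\operatorname{Re}s(Y,X)>1-\varepsilon$ is invertible.
\end{lemma}

\begin{proof}
Put $\|a\|_2=\tr(a^*a)^{1/2}$ and $\eta(Y)=\|M_{Y,X}-1\|_2$, so that $\eta(Y)^2=2-2\operatorname{Re}s(Y,X)$. Let $Y$ and $U$ be simple with $Y\subset Y\ot U$, and let $p\in\End(Y\ot U)$ be a projection onto a copy of $Y$. We have
\[
M_{Y\ot U,X}=(1\ot c_{X,U})(M_{Y,X}\ot1)(1\ot c_{U,X}),
\]
hence $\|M_{Y\ot U,X}-1\ot M_{U,X}\|_2=\eta(Y)$. By naturality, $\|(M_{Y\ot U,X}-1)(p\ot1)\|_2\leq\eta(Y)$. The partial trace of $p$ over $Y$ is a scalar and $\tr p=1/d(U)$. Therefore
\[
d(U)^{-1/2}\eta(U)=\|(1\ot M_{U,X}-1)(p\ot1)\|_2\leq2\eta(Y).
\]
The object $X\ot\ovl X$ has finitely many simple summands $U$, and $\eta(U)>0$ unless $U$ is transparent. So if $\eta(Y)$ is small enough, such a summand with $Y\subset Y\ot U$ is transparent. It is not a fermion, hence $U\cong1$.

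By Frobenius reciprocity, $Y\ot X_i$ is then simple for every simple summand $X_i$ of $X$. Thus $M_{Y,X_i}$ is a scalar, $M_{\ovl Y,X_i}$ is its inverse, and $Y\ot\ovl Y$ is transparent. It contains no fermion, so $Y\ot\ovl Y\cong1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
1. Choose a self-conjugate generator $X$ in which the copies of $1$ carry at least half of the dimension. Then $0\leq s(X,Y)\leq1$ for every $Y$. Consider the Markov chain on the simple objects with transition probabilities $N_{XY}^Zd(Z)/(d(X)d(Y))$, started at $1$, and let $p_n$ be its law at time $n$. For simple $Z$ we have
\[
\sum_Yp_n(Y)s(Y,Z)=s(X,Z)^n .
\]
This tends to $1$ if $Z$ is transparent and to $0$ otherwise. Using the same identity with the roles of $Y$ and $Z$ exchanged, we get for every $j$
\[
\lim_n\sum_Yp_n(Y)s(X,Y)^j=\lim_n\sum_Zp_j(Z)s(X,Z)^n\geq p_j(1).
\]
By part 1 of Proposition \ref{prop:facts}, we can choose $j$ with $p_j(1)>(1-\varepsilon)^j$, where $\varepsilon$ is given by Lemma \ref{lem:near}. If $\Gamma$ is the group of invertible objects, we obtain
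\[
\liminf_np_n(\Gamma)\geq p_j(1)-(1-\varepsilon)^j>0 .
\]
The chain descends to an irreducible chain on the set of $\Gamma$-orbits, which is therefore positive recurrent. It is reversible for the measure which gives the orbit of $Y$ the mass $d(Y)^2/|\mathrm{Stab}_\Gamma(Y)|$, so this measure is finite. Each mass is at least $1$, since the stabilizer is contained in $Y\ot\ovl Y$. Hence there are finitely many orbits.

2. Replacing $\C$ by $\widehat\C$, we assume that $\C$ is reduced. Its universal grading group $A$ is abelian and finitely generated. The monodromy of $g\in\Gamma$ with a simple object $Y$ is a scalar $b(g,\deg Y)$, where $b$ is a bicharacter of $\Gamma\times A$. By part 1, the map $\deg\colon\Gamma\to A$ has finite cokernel. Its kernel is finite too. Indeed, for $g$ in the kernel, $b(g,\cdot)$ is a character of this cokernel, and it determines $g$ up to a transparent object.

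So $\Gamma$ has a free abelian subgroup $\Gamma_0$ of finite index and finite rank, which embeds with finite index in $A/\mathrm{tors}$. The quadratic form $g\mapsto c_{g,g}$ on $\Gamma_0$ is of the form $\beta(g,g)$ for a bicharacter $\beta$. Since the circle is divisible, $\beta$ extends to $A/\mathrm{tors}$. Multiply the braiding by $\beta^{-1}$. For this new unitary braiding, the objects of $\Gamma_0$ have trivial twist and trivial mutual monodromy. Since $A/\Gamma_0$ is finite, a subgroup $\Gamma_1\subset\Gamma_0$ of finite index is transparent. The de-equivariantization by $\Gamma_1$ has one simple object for each $\Gamma_1$-orbit, so it is a fusion category.
\end{proof}

\section{Limits of fusion categories}\label{sec:limits}

In this section, the categories $\C_k$ of Section \ref{sec:ultra} are reduced fusion categories.

\subsection{A subcategory of finite index}

\begin{prop}\label{prop:limit}
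The M\"uger center of $\C^\infty$ contains a category $\Rep(G_1)$, where $G_1$ is a finite product of compact connected simple Lie groups of adjoint type, such that $\Rep(G_1)\vee\C^\infty_{\mathrm{pt}}$ has finite index in $\C^\infty$.
\end{prop}

\begin{proof}
Let $G$ and $F\colon\C^\infty\to\widehat\C$ be given by part 2 of Proposition \ref{prop:facts}.

\emph{The group $G$ is connected.} Let $H$ be a finite quotient of $G$. For most $k$, the objects of $\Rep(H)$ form a fusion subcategory of $\C_k$ with the same fusion ring. For a simple summand $X_i$ of $X$, the characters $Y\mapsto d(Y_k)s(Y_k,X_{i,k})$ of this ring converge to the dimension. The ring has finitely many characters, so they equal the dimension for most $k$. Thus the subcategory is transparent in $\C_k$. Its twists tend to $1$ and $\C_k$ is reduced, so $H$ is trivial.

Let $Y$ be simple. The connected group $G$ acts on $\End(FY)$ with scalar invariants. So this algebra is a full matrix algebra, and $FY$ is a multiple of a simple object.

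\emph{A first subcategory.} Let $\C_1$ consist of the objects $Y$ such that $FY$ is a sum of invertible objects. It contains $\Rep(G)$, and every invertible object of $\widehat\C$ occurs in $FY$ for some $Y\in\C_1$. If $U$ is simple and $\Hom(FU,FU')\neq0$, then $U\subset U'\ot R$ for some $R\in\Rep(G)$. Hence part 1 of Theorem \ref{thm:B}, applied to $\widehat\C$, shows that $\C_1$ has finite index. By Lemma \ref{lem:schreier}, it is generated by finitely many simple objects $Y_a$.

\emph{The group $G_1$.} Write $FY_a=n_ag_a$ with $g_a$ invertible. By comparison of dimensions, $Y_a\ot\ovl Y_a$ is the $G$-module $\End(FY_a)=M_{n_a}(\mathbb C)$. Let $G_1$ be the image of $G$ in $\prod_aPU(n_a)$. A connected irreducible subgroup of $PU(n)$ has trivial centralizer. So the compact connected Lie group $G_1$ has trivial center, and it is a product of simple groups of adjoint type.

The antisymmetrizer in $M_{n_a}(\mathbb C)^{\ot n_a}$ is a $G$-invariant projection of rank one. It defines an invertible subobject $h_a$ of $Y_a^{\ot n_a}$. Then $Y_a^{\ot n_a}\subset h_a\ot(Y_a\ot\ovl Y_a)^{\ot n_a}$, so that $Y_a^{\ot n_a}$ and its conjugate lie in $\Rep(G_1)\vee\C^\infty_{\mathrm{pt}}$. Consequently, every simple object of $\C_1$ is contained in the product of an object of this subcategory with some $\bigotimes_aY_a^{\ot e_a}$, where $0\leq e_a<n_a$.
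\end{proof}

\subsection{The local form of a simple factor}

Fix a simple factor $G$ of $G_1$, with complexified Lie algebra $\g$, and let $\mathcal R^*\subset\C^*$ be the subcategory with the objects of $\Rep(G)$. Let $W=(W_k)$ be the adjoint representation. For most $k$, the eigenvalue of $M_{W_k,W_k}$ on the summand of highest weight $2\theta$ is $e^{2\pi i\hbar_k(\theta,\theta)}$, with $\hbar_k$ real and $\hbar_k\to0$. Let $\Q^*$ be the ultraproduct of the categories $\Q_{\hbar_k}$, restricted to the finite sums of modules $V_\lambda$ with $\lambda$ independent of $k$. Let $\Q_0^*$ be its part with weights in $Q$.

\begin{prop}\label{prop:local}
We have $\hbar_k\neq0$ for most $k$, and there is a unitary braided equivalence $\Q_0^*\to\mathcal R^*$ which preserves the highest weights.
\end{prop}

\begin{proof}
In $\mathcal R^*$ and in $\Q^*_0$, all monodromies are infinitesimally close to $1$. We first turn each of these categories into a symmetric one.

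\emph{Inverting the associator.} The Knizhnik--Zamolodchikov associator $\Phi(A,B)$ defines an isomorphism from completed parenthesized braids onto completed parenthesized chord diagrams \cite{Dri90,BN98}. The inverse isomorphism expresses a chord as $t=\log M$, the symmetry as $cM^{-1/2}$, and a new associator as the old one multiplied by a noncommutative power series in $\log M_{12}$ and $\log M_{23}$. This series converges near $0$, since $\Phi$ does and since the substitution $(A,B)\mapsto(A,\Phi^{-1}B\Phi)$ is tangent to the identity. Formally, these expressions define a symmetric monoidal structure for which $t$ is an infinitesimal braiding, and the construction of Drinfeld applied to $t$ gives back the original structure.

These assertions are finitely many identities $\Theta=0$ in the completed group algebra of the pure braid group $P_4$, where $\Theta$ is a convergent series. Evaluate $\Theta$ on the tautological representation over the local ring of the analytic space $\Hom(P_4,GL_n(\mathbb C))$ at the trivial representation. The result vanishes modulo every power of the maximal ideal, so it is zero by Krull's intersection theorem. Hence $\Theta=0$ in every $n$-dimensional representation close to the trivial one. For four fixed objects, we apply this to the endomorphism algebra of their product, whose dimension does not depend on $k$. So the identities hold in $\mathcal R^*$ and in $\Q_0^*$. Both constructions are functorial, because a linear functor maps each series term by term to the corresponding one.

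\emph{Tannakian duality.} The two symmetric categories so obtained are rigid and semisimple over $K$, with the fusion rules of $\Rep(G)$. A high antisymmetrizer on a power of a given object is an infinitesimal idempotent, hence zero. By \cite[Theorem 7.1]{Del90}, each category is the representation category of a reductive group over $K$. This group is connected, since there is no nontrivial fusion subcategory. By \cite{KLV14}, both categories are equivalent to $\Rep(G_K)$, with the same highest weights.

An infinitesimal braiding on $\Rep(G_K)$ is an invariant element of $\g_K\ot\g_K$, hence a multiple of the Casimir element. By the choice of $\hbar_k$, the two multiples agree. Applying the construction of Drinfeld, we get a braided equivalence $\Psi\colon\Q_0^*\to\mathcal R^*$.

If $\hbar_k=0$ for most $k$, then $t=0$, and $W_k$ generates the representation category of a finite subgroup of $U(\dim\g)$. By the classical theorem of Jordan, its simple objects have bounded dimension. This is impossible, since $G$ has irreducible representations of arbitrarily large dimension.

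\emph{Unitarity.} We argue as in \cite{Reu23}. We may assume that $\Psi$ preserves adjoints of morphisms. Let $T$ be its tensor structure. Since the braidings are unitary, $(T^*)^{-1}$ is another braided tensor structure. The two differ by a braided autoequivalence of $\Q_0^*$ fixing all simple objects. By functoriality, this is a symmetric autoequivalence of $\Rep(G_K)$. It comes from an automorphism of $G_K$ fixing all highest weights, which is inner, so it is monoidally trivial. Thus $T^*T$ acts on the summand $\nu$ of $\lambda\ot\mu$ by $\eta_\lambda\eta_\mu\eta_\nu^{-1}$, for some $\eta_\lambda\in K^\times$. By positivity we may replace $\eta$ by $|\eta|$. Rescaling $T$ by the coboundary of $|\eta|^{-1/2}$ makes it unitary.
\end{proof}

\section{A presentation of the quantum group categories}\label{sec:presentation}

Fix $\g$. In this section, \emph{bounded} means bounded in terms of $\g$ only. The \emph{letters} are $\theta$ and the fundamental weights, and a \emph{word} is a tensor product of letters.

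The morphisms of the simply connected compact group between words of length at most $n$ generate the representation category of their stabilizer. A decreasing chain of compact Lie groups stabilizes. So there is $N_0\geq4$ such that the morphisms between words of length at most $N_0$, called \emph{coupons}, generate all morphisms. A \emph{diagram} is a composite of morphisms $1\ot f\ot1$ with $f$ a coupon. By continuity, for small $\hbar$, every morphism of $\Q_\hbar$ between bounded words is a linear combination of diagrams of bounded size.

Let $\E\neq0$ be a unitary multifusion category, which we take strict. A \emph{functor of order $N$} from $\Q_\hbar$ to $\E$ assigns objects to the letters, and linear maps to the morphism spaces between words of length at most $N$. It must preserve identities, compositions, tensor products and adjoints within this range.

\begin{thm}\label{thm:presentation}
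There are $N$ and $\varepsilon>0$, depending only on $\g$, with the following property. Suppose that $0<\hbar<\varepsilon$ and that there is a functor of order $N$ from $\Q_\hbar$ to $\E$. Then $\ell=1/\hbar$ belongs to $m\Z$, and there is a unitary tensor functor $\Q(\g,\ell)\to\E$ which agrees with the given one on letters and coupons.
\end{thm}

The proof occupies this section. It uses finitely many types of relations between diagrams, all of bounded size, and $N$ and $\varepsilon$ are chosen at the end so that these relations hold in $\E$.

Let $\D\subset\E$ be the category whose objects are the words and whose morphisms are spanned by the images of the diagrams, completed under sums and subobjects. It is closed under adjoints. The ribbon relations and the relations which move a coupon across a strand have bounded size, so $\D$ is a ribbon $C^*$-category. Its unit need not be simple. The right partial trace $\Tr_X\colon\End(Y\ot X)\to\End(Y)$ is positive and faithful.

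\subsection{Annular diagrams and the level}

For $Y\in\D$ and a bounded module $V$, let $L_V(Y)\in\End(Y)$ be the loop colored by $V$ around $Y$. These operators are natural in $Y$, additive and multiplicative in $V$, and $L_V^*=L_{\ovl V}$. We say that $Y$ has \emph{type} $x$ if $L_V(Y)=\chi_x(V)$ for all fundamental modules $V$. The unit has type $\rho$.

An \emph{annular diagram} $a\colon X\to X'$ is a diagram with an extra straight strand, starting and ending on the left, which braids with the others and meets no coupon. Coloring this strand by $Y$ gives a morphism $a_Y\colon Y\ot X\to Y\ot X'$, natural in $Y$.

\begin{lemma}\label{lem:trace}
For every bounded annular diagram $a\colon X\to X$, there is a polynomial $p_a$ of bounded degree in the fundamental characters such that $\Tr_X(a_Y)=p_a(L(Y))$. The same polynomial works in $\D$ and in $\Q_\hbar$.
\end{lemma}

\begin{proof}
Closing $X$ gives a closed graph in the complement of the extra strand. It is isotopic to the closure, around this strand, of a bounded ordinary diagram $f\in\End(X'')$. Decomposing $X''$ into simple modules writes this closure as a combination of loops $L_{V_\mu}$ with $\mu$ bounded. Each $V_\mu$ is a polynomial in the fundamental modules.
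\end{proof}

\begin{lemma}\label{lem:level}
We have $1/\hbar\in m\Z$.
\end{lemma}

\begin{proof}
Put $V=V_\theta$. If $Y$ has type $x$ with $\delta(x)\neq0$, and $U$ is bounded, then
\begin{equation}\label{eq:klimyk}
\Tr_V\big(L_U(Y\ot V)\big)=\sum_\nu m_V(\nu)\frac{\delta(x+\nu)}{\delta(x)}\chi_{x+\nu}(U).
\end{equation}
Indeed, by Lemma \ref{lem:trace}, both sides multiplied by $\delta(x)$ are linear combinations of the functions $x\mapsto q^{2(x,\mu)}$ with $\mu\in P$ bounded. By the Brauer--Klimyk rule in $\Q_\hbar$, they agree at $x=\lambda+\rho$ for $\lambda$ in a large bounded box. These functions restrict to distinct characters of $P$, so the two sides agree identically.

Suppose that $1/\hbar\notin m\Z$. Let $x=\rho+n\theta$ satisfy $(x,\theta)<1/\hbar$, and suppose that some $Y\neq0$ has type $x$. Put $y=x+\theta$.

We claim that $\chi_{x+\nu}\neq\chi_y$ for every weight $\nu\neq\theta$ of $V$. Otherwise $x+\nu=w(y-\beta/\hbar)$ with $w\in W$ and $\beta\in Q^\vee$. Since $\|x+\nu\|<\|y\|$, we have $2(\hbar y,\beta)>\|\beta\|^2$. Now $\hbar y=\tau\theta^\vee/2+O(\hbar)$ with $0\leq\tau\leq1$, and $\theta^\vee=\theta/m$ is a shortest nonzero vector of $Q^\vee$. For small $\hbar$, this forces $\beta=\theta^\vee$. Then $\theta/(m\hbar)=y-w^{-1}(x+\nu)\in Q$. As $\theta$ is primitive in $Q$, we get $1/\hbar\in m\Z$, a contradiction.

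Choose a polynomial $p$ of bounded degree in the fundamental characters which equals $1$ at $y$ and $0$ at the other points $x+\nu$. Put $e=p(L(Y\ot V))$. By \eqref{eq:klimyk},
\[
\Tr_V(e^*e)=\delta(y)/\delta(x).
\]
The same formula and faithfulness give $(L_U-\chi_y(U))e=0$ for fundamental $U$. If $(y,\theta)<1/\hbar$, then $\delta(y)>0$, and the range of $e$ is a nonzero object of type $y$.

Starting from the unit, we thus reach the first $n$ for which $(y,\theta)\geq1/\hbar$. Equality is excluded, since $(P,\theta)\subset m\Z$. For the other positive roots $\alpha$, we have $(\theta,\alpha)\in\{0,m\}$, so $0<(y,\alpha)<1/\hbar$. Exactly one factor of $\delta(y)$ is therefore negative. This contradicts the positivity of $\Tr_V(e^*e)$.
\end{proof}

\subsection{Annular diagrams span the morphisms}

From now on, $\Q=\Q(\g,\ell)$ with $\ell=1/\hbar$. The point of the next lemma is that the bound does not depend on $\lambda$ or on $\ell$.

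\begin{lemma}\label{lem:span}
For bounded words $X,X'$ and any $\lambda\in\Lambda$, the space $\Hom_\Q(\lambda\ot X,\lambda\ot X')$ is spanned by the morphisms $a_\lambda$ with $a$ a bounded annular diagram.
\end{lemma}

\begin{proof}
By Frobenius reciprocity, it suffices to treat $\Hom(\lambda,\lambda\ot U)$ with $U$ bounded and simple. For $f\colon Z\to Z\ot U$, let $a(Z,f)$ be the annular diagram in which a strand $Z$, carrying the coupon $f$, encircles the extra strand. The map
\[
\bigoplus_{\mu\in\Lambda}\Hom(\mu,\mu\ot U)\longrightarrow\bigoplus_{\lambda\in\Lambda}\Hom(\lambda,\lambda\ot U),\qquad f\longmapsto\big(a(\mu,f)_\lambda\big)_\lambda,
\]
is the $S$-transformation of the punctured torus, which is invertible \cite[Section 3.1]{BK01}. So the $a(\mu,f)_\lambda$ span. We show that bounded $\mu$ suffice.

For $\mu=\sum\mu_j\omega_j\in\Lambda$, the module $V_\mu$ is both a Weyl module and a dual Weyl module. Let $v_\mu$ be its highest weight vector. For a $U_q(\g)$-morphism $f\colon V_\mu\to V_\mu\ot U$, let $\langle f\rangle\in U_0$ be the coefficient of $v_\mu$ in $f(v_\mu)$. By the presentation of Weyl modules over the positive part of $U_q(\g)$ \cite{Lus93}, the map $f\mapsto\langle f\rangle$ is a bijection onto
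\[
\{u\in U_0: E_j^{(n)}u=0\text{ for all $j$ and all }n>\mu_j\}.
\]
This is the formula of \cite{PRV67}. Choose a bounded $n_0$ with $E_j^{(n)}U=0$ for $n\geq n_0$.

Suppose that $\mu_i>n_0$, and put $\mu'=\mu-\omega_i$. The two spaces above for $\mu$ and $\mu'$ coincide. The module $V_\mu$ is a direct summand of $V_{\omega_i}\ot V_{\mu'}$, and compressing $1\ot f'$ to it preserves $\langle f'\rangle$. Hence every $f$ is such a compression. On the other hand,
\[
a(\omega_i\ot\mu',1\ot f')_\lambda=\chi_{\lambda+\rho}(V_{\omega_i})\,a(\mu',f')_\lambda .
\]
The left side is $a(\mu,f)_\lambda$ plus terms $a(\nu,f_\nu)_\lambda$ with $\nu$ of smaller height. We conclude by induction on the height.
\end{proof}

\begin{lemma}\label{lem:phi}
Let $Y\in\D$ have type $\lambda+\rho$, with $\lambda\in\Lambda$.
\begin{enumerate}
\item For bounded words $X,X'$, there is a unique linear map
\[
\varphi_Y\colon\Hom_\Q(\lambda\ot X,\lambda\ot X')\to\Hom_\D(Y\ot X,Y\ot X')
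\]
with $\varphi_Y(a_\lambda)=a_Y$ for all bounded annular diagrams $a$. These maps preserve compositions, adjoints and partial traces, and $\varphi_Y(f\ot1)=\varphi_Y(f)\ot1$.
\item Let $e\colon\mu\to\lambda\ot X''$ and $u\colon Y'\to Y\ot X''$ be isometries with $uu^*=\varphi_Y(ee^*)$, where $X''$ is bounded. Then $Y'$ has type $\mu+\rho$, it is nonzero if $Y$ is, and
\[
\varphi_Y\big((e\ot1)f(e^*\ot1)\big)=(u\ot1)\varphi_{Y'}(f)(u^*\ot1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $r$ be a linear combination of bounded annular diagrams with $r_\lambda=0$. By Lemma \ref{lem:trace}, $\Tr_X(r_Y^*r_Y)$ is the same scalar as $\Tr_X(r_\lambda^*r_\lambda)=0$. Hence $r_Y=0$. With Lemma \ref{lem:span}, this defines $\varphi_Y$. The stated properties hold on annular diagrams.

2. An annular diagram around $Y\ot X''$ is an annular diagram around $Y$. Applying this to the loops and using naturality gives the type of $Y'$. Applying it to a diagram representing $f$ gives the formula. Finally, $\Tr_{X''}(uu^*)=d(\mu)/d(\lambda)>0$.
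\end{proof}

\subsection{Construction of the functor}

Write $\nu\preceq\lambda$ if $\lambda-\nu$ is dominant. If $\lambda\in\Lambda$, then $\Lambda$ contains every dominant $\nu\preceq\lambda$. Choose isometries $e_{\lambda,i}\colon\lambda+\omega_i\to\lambda\ot\omega_i$ whenever $\lambda+\omega_i\in\Lambda$. For a word $w$ in the fundamental weights with sum $|w|$, let $e_{\lambda,w}\colon\lambda+|w|\to\lambda\ot w$ be their composite.

\begin{lemma}\label{lem:skeleton}
There are nonzero objects $Y_\lambda\in\D$ of type $\lambda+\rho$ for $\lambda\in\Lambda$, with $Y_0=1$, and isometries $u_{\lambda,i}\colon Y_{\lambda+\omega_i}\to Y_\lambda\ot\omega_i$ whose composites satisfy
\begin{equation}\label{eq:skeleton}
u_{\lambda,w}u_{\lambda,w'}^*=\varphi_{Y_\lambda}(e_{\lambda,w}e_{\lambda,w'}^*)
\end{equation}
for all bounded $w,w'$ with $|w|=|w'|$.
\end{lemma}

\begin{proof}
We argue by induction on the height of $\mu=\lambda+|w|$. Let $I=\{i:\mu_i>0\}$, put $\nu=\mu-\sum_{i\in I}\omega_i$, and fix an ordering $w_0$ of $I$. Choose an isometry $v\colon Y_\mu\to Y_\nu\ot w_0$ onto the range of $\varphi_{Y_\nu}(e_{\nu,w_0}e_{\nu,w_0}^*)$. For $i\in I$, choose an ordering $w_i$ of $I\setminus\{i\}$ and put
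\[
u_{\mu-\omega_i,i}=(u_{\nu,w_i}^*\ot1)\,\varphi_{Y_\nu}(e_{\nu,w_ii}e_{\nu,w_0}^*)\,v .
\]
By the induction hypothesis, this is an isometry, and $u_{\nu,w}=\varphi_{Y_\nu}(e_{\nu,w}e_{\nu,w_0}^*)v$ for every ordering $w$ of $I$. So \eqref{eq:skeleton} holds at $\nu$ for two orderings of $I$.

By part 2 of Lemma \ref{lem:phi}, we may cancel a common initial segment of the two words. This gives \eqref{eq:skeleton} for the pairs $(w,w')=(i,i)$ and $(ij,ji)$, $i\neq j$, which end at $\mu$. The same lemma then gives the case $w=w'$ by induction on the length, and the case where $w$ and $w'$ differ by an adjacent transposition. The general case follows by composition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:presentation}]
Let $0\neq f\colon\lambda\ot X\to\mu\ot X'$, with $X$ and $X'$ of length at most $N_0$. Then $\lambda-\mu$ is bounded. So there are $\nu\preceq\lambda,\mu$ and bounded words $w,w'$ with $\lambda=\nu+|w|$ and $\mu=\nu+|w'|$. Put
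\[
F(f)=(u_{\nu,w'}^*\ot1)\,\varphi_{Y_\nu}\big((e_{\nu,w'}\ot1)f(e_{\nu,w}^*\ot1)\big)\,(u_{\nu,w}\ot1)\colon Y_\lambda\ot X\to Y_\mu\ot X' .
\]
By \eqref{eq:skeleton}, this does not depend on $w$ and $w'$. By part 2 of Lemma \ref{lem:phi}, it is unchanged when the coordinatewise minimum of $\lambda$ and $\mu$ is replaced by a nearby smaller $\nu$. Using one $\nu$ for three weights, we see that $F$ preserves compositions. It also preserves adjoints and identities, $F(f\ot1)=F(f)\ot1$, and $F(1\ot g)=1\ot g$ for a coupon $g$.

Now let $X=X_1\cdots X_n$ be a word of arbitrary length. A \emph{path} is a sequence of isometries $f_j\colon\lambda_j\to\lambda_{j-1}\ot X_j$, taken from fixed orthonormal bases, with $\lambda_0=0$. It defines an isometry $\pi\colon\lambda_n\to X$ in $\Q$. Composing the $F(f_j)$ gives an isometry $F(\pi)\colon Y_{\lambda_n}\to X$ in $\D$. In both categories, the ranges of these isometries are orthogonal and sum to $X$. Hence
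\[
\Xi(\pi'\pi^*)=F(\pi')F(\pi)^*,
\]
for paths with the same endpoint, defines a $*$-functor $\Xi$ on the words of $\Q$. It is faithful since $Y_\lambda\neq0$.

A morphism $1\ot g\ot1$, with $g$ a coupon, changes at most $N_0$ consecutive steps of a path. By the properties of $F$, its matrix in the bases of paths is the same in $\Q$ and in $\D$. So $\Xi$ maps the value of every diagram in $\Q$ to its value in $\D$.

Apply this first to $\E=\Q$. Then $\Xi$ embeds each morphism space of $\Q$ in its subspace spanned by diagrams, so the diagrams span all morphisms of $\Q$. For general $\E$, it follows that $\Xi$ preserves tensor products. It extends to sums and subobjects, and gives the required functor.
\end{proof}

\section{The Jordan theorem and the statistical dimensions}\label{sec:final}

\subsection{Proof of the Jordan theorem}

\begin{prop}\label{prop:global}
In the situation of Proposition \ref{prop:local}, for most $k$, the subcategory of $\C_k$ generated by $W_k$ is the image of a braided functor $\Q_0(\g,\ell_k)^\pm\to\C_k$.
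\end{prop}

\begin{proof}
Reversing the braidings if necessary, we assume that $\hbar_k>0$. The fundamental modules need not belong to $\Q_0^*$, so we realize them as bimodules. For $a\in P/Q$, choose a simple module $U_a$ with weights in the class $a$, with $U_0=1$. The objects $A_a=U_a\ot\ovl U_a$ are Q-systems in $\Q_0^*$. By Proposition \ref{prop:local}, they give Q-systems in $\C_k$ for most $k$. Let $\E_k$ be the unitary multifusion category formed by the $A_a$-$A_b$-bimodules in $\C_k$, for all $a$ and $b$. Its $(0,0)$ corner is $\C_k$.

For a module $V$ of class $b$, the formula
\[
V\longmapsto\bigoplus_a\Psi(U_a\ot V\ot\ovl U_{a+b})
\]
defines a unitary tensor functor from $\Q^*$ to the ultraproduct of the $\E_k$. For most $k$, it gives a functor of order $N$ from $\Q_{\hbar_k}$ to $\E_k$, because this involves finitely many identities. Theorem \ref{thm:presentation} yields a tensor functor $\Q(\g,\ell_k)\to\E_k$.

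Restrict it to $\Q_0(\g,\ell_k)$ and take the $(0,0)$ corner. We obtain a tensor functor to $\C_k$ which maps $V_\theta$ to $W_k$ and the braiding of $V_\theta$ to that of $W_k$. For large $\ell_k$, the object $V_\theta$ generates $\Q_0(\g,\ell_k)$. Indeed, the monoid of dominant weights in $Q$ has finitely many generators, and each occurs in a fixed power of $V_\theta$. So the functor is braided and has the stated image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
1. Suppose that the statement fails for $\C_k$ with $J=k$, for every $k$. Let $W_1,\dots,W_r$ be the adjoint representations of the simple factors of the group $G_1$ of Proposition \ref{prop:limit}. They generate $\Rep(G_1)$. Let $\S_k\subset\C_k$ be generated by the $W_{i,k}$ and the invertible objects.

Let $Y$ be an invertible object of $\C_k$, or $W_{j,k}$ with $j\neq i$. For most $k$, the object $W_{i,k}\ot Y$ is simple, so that $M_{W_{i,k},Y}$ is a scalar. Since $W_{i,k}\subset W_{i,k}\ot W_{i,k}$, this scalar equals its square, hence is $1$. So the subcategories generated by the $W_{i,k}$ and $(\C_k)_{\mathrm{pt}}$ centralize one another. By Proposition \ref{prop:global}, $\S_k$ is the image of a braided functor of the required form.

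By Proposition \ref{prop:limit}, there are objects $Z\supset1$ and $Y_1\in\Rep(G_1)\vee\C^\infty_{\mathrm{pt}}$ with $X\ot Z\subset Z\ot Y_1$. This inclusion holds in $\C_k$ for most $k$, with $Y_{1,k}\in\S_k$. By iteration, every simple object of $\C_k$ is contained in $Z_k\ot Y$ for some simple $Y\in\S_k$. Therefore
\[
\dim\C_k\leq\sum_Yd(Z_k\ot Y)^2=d(Z_k)^2\dim\S_k .
\]
The numbers $d(Z_k)$ are bounded and the Lie algebras do not depend on $k$, a contradiction.

2. The category $\S$ contains the M\"uger center of $\C$. By parts 3 and 4 of Proposition \ref{prop:facts}, we have $\dim\S'\leq2J$, which leaves finitely many possibilities. The M\"uger center $\S\cap\S'$ of $\S$ is the image of a pointed category, so it is pointed. Its centralizer is $\S\vee\S'$. Finally, $Y\ot\ovl Y$ centralizes every invertible object when $Y$ is simple.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
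Any nontrivial simple object generates $\C$. If $\S=\mathrm{Vec}$, then $\dim\C\leq J$, which leaves finitely many categories. Otherwise one factor in Theorem \ref{thm:A} has a nontrivial image, and this image is $\C$. A dominant braided functor onto a modular category is a modularization.
\end{proof}

\subsection{The range of the statistical dimension}

\begin{lemma}\label{lem:qdims}
For fixed $\g$, the dimensions of the simple objects of all the categories $\Q(\g,\ell)$ form a well-ordered set.
\end{lemma}

\begin{proof}
Suppose that the numbers $\delta(x_k)/\delta(\rho)$, with $x_k=\lambda_k+\rho$, are strictly decreasing. They are bounded and $\ell_k\to\infty$. Each factor of $\delta(\rho)$ is of order $1/\ell_k$, and each factor of $\delta(x_k)$ is at least of this order. So each $(x_k,\alpha)$ stays at bounded distance from $\{0,\ell_k\}$.

Along a subsequence, $x_k=\ell_kv+x'$, where $v$ is a fixed coweight and $x'\in P$ is fixed and regular. Then $\delta(x_k)=|\delta(x')|=\delta(\lambda'+\rho)$ for a fixed dominant weight $\lambda'$. The dimension is thus a product of factors $\sin(\pi a/\ell_k)/\sin(\pi b/\ell_k)$ with fixed $a\geq b>0$. These factors are nondecreasing in $\ell_k$ for large $\ell_k$, a contradiction.
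\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The set $\Delta$ is closed by the construction of $\C^\infty$ in Section \ref{sec:ultra}. Unitary tensor functors preserve dimensions. By part 2 of Theorem \ref{thm:B}, every element of $\Delta$ is therefore the dimension of an object of a unitary braided fusion category, hence a cyclotomic integer.

Sums, products and finite unions of well-ordered sets of positive real numbers are well-ordered. So it suffices to show, for each $D$, that the numbers $d(Y)^2$ form a well-ordered set, where $Y$ is a simple object of dimension at most $D$ in a unitary braided fusion category. We may pass to the subcategory generated by $Y$ and de-equivariantize. After this, we apply Theorem \ref{thm:A} to the resulting reduced category, and we consider each simple summand $Y_1$ of the image of $Y$.

The object $Y_1\ot\ovl Y_1$ is a sum of at most $D^2$ simple objects of $\S\vee\S'$. This category is the image of
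\[
\Q_0(\g_1,\ell_1)^\pm\boxtimes\dots\boxtimes\Q_0(\g_r,\ell_r)^\pm\boxtimes\C_{\mathrm{pt}}\boxtimes\S',
\]
whose M\"uger center is pointed. By part 4 of Proposition \ref{prop:facts}, it is a de-equivariantization by a group of transparent invertible objects. A simple object $B=\lambda_1\boxtimes\dots\boxtimes\lambda_r\boxtimes g\boxtimes E$ splits into $n$ summands of equal dimension, where $n$ is at most the order of the stabilizer of $B$ in this group. The stabilizer embeds in the product of the M\"uger centers of the factors other than $\C_{\mathrm{pt}}$, so $n$ is bounded in terms of $D$. Each summand has dimension
\[
d(\lambda_1)\cdots d(\lambda_r)\,d(E)/n .
\]
There are finitely many possibilities for the $\g_i$, for $d(E)$ and for $n$. Lemma \ref{lem:qdims} shows that the numbers $d(Y_1)^2$ lie in a well-ordered set depending only on $D$. So do the $d(Y_1)$, and so does $d(Y)$, which is a sum of at most $D$ of them.

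The last assertion of the theorem follows, since the sectors of finite index of a conformal net form a unitary braided category.
\end{proof}

\begin{cor}\label{cor:nets}
Let $\mathcal A$ be any conformal net. Let $\iota_a$ and $\iota_b$ be the inclusions of $\mathcal A(I)$ in two irreducible relatively local extensions of finite index, and let $\sigma$ be a sector of $\mathcal A$ of finite index. If $\beta\subset\iota_b\sigma\ovl\iota_a$, then the index of $\beta$ lies in a cyclotomic field. In particular, only countably many indices arise from conformal nets in this way.
\end{cor}

\begin{proof}
The endomorphisms $\gamma_a=\ovl\iota_a\iota_a$ and $\gamma_b=\ovl\iota_b\iota_b$ are sums of sectors of $\mathcal A$, and so is $\ovl\iota_b\beta\iota_a\subset\gamma_b\sigma\gamma_a$. By Theorem \ref{thm:C},
\[
d(\beta)^2=\frac{d(\ovl\iota_b\beta\iota_a)^2}{d(\gamma_a)\,d(\gamma_b)}
\]
is a quotient of cyclotomic integers.
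\end{proof}

\end{document}
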